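\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem,hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}
\setlist[enumerate,1]{label={\arabic*.}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\paren}[1]{\left(#1\right)}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\summod}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\e}[1]{e\paren{#1}}
\newcommand{\leg}[2]{\paren{\frac{#1}{#2}}}
\newcommand{\wbar}[1]{\overline{#1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title[Sali\'e sums on $GL(3)$]{Sali\'e sums on $GL(3)$:\\ Prime moduli and the Sato--Tate law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arithmetic Kuznetsov formulae on $GL(3)$ detect cancellation among long-element Kloosterman sums when the moduli carry a smooth weight, but they do not reach prime moduli.
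We treat prime moduli for the metaplectic version of these sums, the $GL(3)$ Sali\'e sums.
We save a power over the square-root cancellation bound with arbitrary bounded weights on both moduli, as long as each modulus exceeds the square root of the other by a small power.
This gives their horizontal Sato--Tate law, which is the rank-two analog of the theorem of Duke, Friedlander and Iwaniec: for primes $p$ and $q$, the square roots of $q$ modulo $p$ and of $p$ modulo $q$ are jointly equidistributed.
A corresponding law follows in every higher rank.
The main tool is a bound for bilinear forms over the rational flags in three-space.
\end{abstract}

\maketitle

\section{Introduction}

Linnik \cite{Linnik} predicted that the Kloosterman sums $S(m,n;c)$ cancel as the modulus varies, and Kuznetsov \cite{Kuz} obtained a power saving of this kind from the spectral theory of $SL(2,\Z)$.
The deeper form of the question restricts the modulus to the primes.
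There the expected answer is the horizontal Sato--Tate law of Katz \cite{Katz}, which remains open.
The corresponding problem has been solved in half-integral weight, where the Kloosterman sum is replaced by the Sali\'e sum
\[ T(m,n;c) = \sum_{\substack{x\summod{c}\\ x\bar{x}\equiv 1\summod{c}}} \leg{x}{c} \e{\frac{mx+n\bar{x}}{c}}, \qquad \e{t}=e^{2\pi i t}. \]
This is symmetric in $m$ and $n$, and for $(c,2n)=1$ we have \cite[Lemma 12.4]{IK}
\begin{align}
\label{eq:Salie}
	T(m,n;c) = \varepsilon_c \leg{n}{c} \sqrt{c}\, \rho_2(mn;c), \qquad \rho_h(D;c) := \sum_{\substack{\nu\summod{c}\\ \nu^2\equiv D\summod{c}}} \e{\frac{h\nu}{c}},
\end{align}
with $\varepsilon_c=1$ or $i$ according as $c\equiv1$ or $3\pmod 4$.
The Sato--Tate law for $T(m,n;p)$ is therefore the following theorem \cite{DFI,Toth}.
\begin{thm}[Duke, Friedlander, Iwaniec; T\'oth]
\label{thm:DFI}
	If $D\in\Z$ is not a square, the fractions $\nu/p$ with $p\le X$ prime and $\nu^2\equiv D\pmod p$ become equidistributed modulo one as $X\to\infty$.
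\end{thm}

The study of these questions on $GL(3)$ goes back to Bump, Friedberg and Goldfeld \cite{BFG}.
The long-element Kloosterman sum has indices $m,n\in\Z^2$ and two moduli $c=(c_1,c_2)$, and for $(c_1,c_2)=1$ it is given by
\[ S_{w_l}(\psi_m,\psi_n,c) = S(m_1,-n_2c_2;c_1)\,S(m_2c_1,-n_1;c_2). \]
For moduli of sizes $C_1$ and $C_2$, the natural parameters are
\begin{align}
\label{eq:Xdef}
	X_1 = \frac{C_1^2}{C_2}, \qquad X_2 = \frac{C_2^2}{C_1}.
\end{align}
Buttcane \cite{But0} found cancellation over the moduli when $X_1$ and $X_2$ are both large, and his arithmetic Kuznetsov formula \cite{But1} gave a much stronger bound.
\begin{thm}[Buttcane]
\label{thm:But}
	If $m_1n_2,m_2n_1>0$, $X_1X_2>1$ and $f$ is smooth and compactly supported on $(\R^+)^2$, then
	\[ \sum_{c\in\N^2} \frac{S_{w_l}(\psi_m,\psi_n,c)}{c_1c_2} f\paren{\tfrac{X_1c_2}{c_1^2},\tfrac{X_2c_1}{c_2^2}} \ll_{m,n,f,\epsilon} (X_1X_2)^{\frac{5}{14}+\epsilon}+X_1^{-1-\epsilon}+X_2^{-1-\epsilon}. \]
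\end{thm}
Square-root cancellation in the individual terms gives only $(X_1X_2)^{\frac12+\epsilon}$.
The remaining signs of the indices are treated in \cite{But2}.

The smoothness of $f$ is essential in Theorem \ref{thm:But}, and to our knowledge nothing like Theorem \ref{thm:DFI} has been available on $GL(3)$.
We supply such a theorem here.
For coprime odd moduli, define the $GL(3)$ Sali\'e sum
\begin{align}
\label{eq:GL3Salie}
	T_{w_l}(\psi_m,\psi_n,c) = T(m_1,-n_2c_2;c_1)\,T(m_2c_1,-n_1;c_2).
\end{align}
Sums of this shape belong to the long Weyl element on the metaplectic double cover of $GL(3)$; see Mao \cite{Mao}, where the Kloosterman integrals of that group are matched with integrals over symmetric matrices.
We will need only the definition \eqref{eq:GL3Salie}.
Below, $c\sim C$ means $C\le c<2C$.
\begin{thm}
\label{thm:Bilinear}
	There is an absolute constant $\delta>0$ with the following property.
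	Suppose $m_1m_2n_1n_2\ne0$ and $C_1,C_2\ge1$, and let $\alpha,\beta$ be any sequences bounded by one and supported on integers prime to $2m_1m_2n_1n_2$.
	Then
	\[ \sum_{\substack{c_1\sim C_1,\ c_2\sim C_2\\ (c_1,c_2)=1}} \alpha(c_1)\beta(c_2) \frac{T_{w_l}(\psi_m,\psi_n,c)}{c_1c_2} \ll_{m,n,\epsilon} (X_1X_2)^{\frac12+\epsilon}\paren{X_1^{-\delta}+X_2^{-\delta}}. \]
\end{thm}
This saves a power whenever $C_1^{1/2+\eta}\le C_2\le C_1^{2-\eta}$ with $\eta>0$, which is the range of \cite{But0}.
Since the weights are arbitrary, they may be the M\"obius function or the characteristic function of the primes.

For primes we obtain the complete distribution.
Given non-zero integers $D_1,D_2$, let $\mathcal{P}(X)$ be the set of $(p_1,p_2,\nu_1,\nu_2)$ where $p_1,p_2\le X$ are distinct primes not dividing $2D_1D_2$, $0\le\nu_i<p_i$, and
\[ \nu_1^2\equiv D_1p_2 \pmod{p_1}, \qquad \nu_2^2\equiv D_2p_1\pmod{p_2}. \]
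\begin{thm}
\label{thm:Primes}
	For large $X$ we have $\abs{\mathcal{P}(X)}\asymp (X/\log X)^2$.
	For any intervals $I_1,I_2\subset[0,1)$, the number of elements of $\mathcal{P}(X)$ with $\nu_1/p_1\in I_1$ and $\nu_2/p_2\in I_2$ is
	\[ \abs{I_1}\abs{I_2}\abs{\mathcal{P}(X)}+O\paren{X^{2-\delta}}. \]
	Here $\delta>0$ is absolute and the implied constants depend only on $D_1,D_2$.
\end{thm}
Take $D_1=-m_1n_2$ and $D_2=-m_2n_1$.
By \eqref{eq:Salie},
\begin{align}
\label{eq:SalieToRoots}
	\frac{T_{w_l}(\psi_m,\psi_n,c)}{\sqrt{c_1c_2}} = \varepsilon_{c_1}\leg{m_1}{c_1}\varepsilon_{c_2}\leg{-n_1}{c_2} \rho_2(D_1c_2;c_1)\,\rho_2(D_2c_1;c_2).
\end{align}
After removing the root of unity in front, the non-zero values of \eqref{eq:SalieToRoots} at prime moduli are therefore distributed like $4\cos\theta_1\cos\theta_2$, with $\theta_1,\theta_2$ independent and uniform.
This is the horizontal Sato--Tate law for $T_{w_l}$.

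The case $D_1=D_2=1$ is a complement to quadratic reciprocity.
Whether $q$ has a square root modulo $p$ is tied to whether $p$ has a square root modulo $q$, but when both roots exist, their positions are independent.

The law also extends to $GL(r+1)$ for every $r\ge2$, where each of the $r$ moduli interacts with its two neighbors.
\begin{thm}
\label{thm:AllRanks}
	Let $r\ge2$, and let $\mathcal{P}_r(X)$ consist of the tuples of distinct odd primes $p_1,\ldots,p_r\le X$ and roots $0\le\nu_i<p_i$ of
	\[ \nu_i^2\equiv p_{i-1}p_{i+1}\pmod{p_i}, \qquad 1\le i\le r, \]
	where $p_0=p_{r+1}=1$.
	Then $\abs{\mathcal{P}_r(X)}\asymp_r(X/\log X)^r$ for large $X$, and the number of these tuples with $(\nu_i/p_i)_i$ in a box $I\subset[0,1)^r$ is $\abs{I}\abs{\mathcal{P}_r(X)}+O_r(X^{r-\delta_r})$, for some $\delta_r>0$.
\end{thm}

Much is known about either one of the two roots in Theorem \ref{thm:Primes} by itself.
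Sums of $\rho_h(D;c)$ over $c$ are bounded uniformly in $D$ in \cite{DFIWeyl}, and Grimmelt and Merikoski \cite{GM} give a version of Theorem \ref{thm:DFI} in which $-D$ may be as large as $X^{1+o(1)}$.
Dunn, Kerr, Shparlinski and Zaharescu \cite{DKSZ} fix the modulus and vary the prime under the root, and Shkredov, Shparlinski and Zaharescu \cite{SSZ} average over both.
Joint equidistribution of the roots of fixed polynomials to a common, typically composite, modulus is proved in \cite{KS,Zehavi}.

The new difficulty in \eqref{eq:GL3Salie} is that each variable is the modulus of one factor and the argument of the other, so that neither sum can be completed.
Nor can the oscillation of the two factors separately be enough, as the example $\leg{c_2}{c_1}\leg{c_1}{c_2}$ shows.
We will pass to a larger space, where one can move along arithmetic progressions on which a third modulus stays fixed.

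\section{Results}
\label{sect:Results}

\subsection{Bilinear forms in quadratic roots}
Fix non-zero integers $D_1,D_2$, and call $c\in\N^2$ \emph{admissible} if $c_1$ and $c_2$ are prime to each other and to $2D_1D_2$.
The three theorems above come from the following estimate.
\begin{thm}
\label{thm:Roots}
	Let $0\ne h\in\Z^2$ and $C_1,C_2\ge1$, and put $X_0=\min(X_1,X_2)$ with $X_i$ as in \eqref{eq:Xdef}.
	If $\abs{\alpha},\abs{\beta}\le1$, then
	\[ \sum_{\substack{c_1\sim C_1,\ c_2\sim C_2\\ c\text{ admissible}}} \alpha(c_1)\beta(c_2)\,\rho_{h_1}(D_1c_2;c_1)\,\rho_{h_2}(D_2c_1;c_2) \ll \abs{h}^3(C_1C_2)^{1+\epsilon}X_0^{-\delta}, \]
	where $\delta>0$ is absolute and the implied constant depends on $D_1,D_2,\epsilon$.
	If $D_1,D_2<0$, we may take $\delta=\frac{1}{200}$.
\end{thm}
Theorem \ref{thm:Bilinear} is the case $h=(2,2)$, by \eqref{eq:SalieToRoots} and $C_1C_2=X_1X_2$.
Theorems \ref{thm:Primes} and \ref{thm:AllRanks} are deduced in Section \ref{sect:Primes}.

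\subsection{Bilinear forms over flags}
Vectors will be rows.
A \emph{flag} is a pair $(v,w)$ of primitive vectors in $\Z^3$ with $v\cdot w=0$; we think of the line through $v$ inside the plane $w^\perp$.
Let $\Gamma=SL(3,\Z)$ and let $U\subset\Gamma$ be the group of lower-triangular unipotent matrices.
Sending a matrix with rows $v,\tilde{v},u$ to $(v,v\times\tilde{v})$ identifies $U\backslash\Gamma$ with the set of flags.
We define
\begin{align}
\label{eq:xiDef}
	\xi_1(v,w) = \frac{\tilde{v}\cdot v}{\abs{v}^2}, \qquad \xi_2(v,w) = \frac{(v\times u)\cdot w}{\abs{w}^2},
\end{align}
where $\tilde{v}$ and $u$ are any integer vectors with $v\times\tilde{v}=w$ and $u\cdot w=1$.
These are the subdiagonal entries of the unipotent factor in the Iwasawa decomposition of that matrix, and modulo one they depend only on the flag.
Put
\[ \psi_h(v,w) = \e{h_1\xi_1(v,w)+h_2\xi_2(v,w)}. \]

Summing $\psi_h$ over flags against a function of $\abs{v}$ and $\abs{w}$ gives the value at the identity of a spherical Poincar\'e series, as in \cite{BFG}.
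Our main estimate says that this series still has cancellation when the line and the plane are weighted arbitrarily.
\begin{thm}
\label{thm:Flags}
	Let $0\ne h\in\Z^2$, and let $V,W\ge1$ satisfy
	\[ Y:=\min\paren{\frac{V^2}{W},\frac{W^2}{V}}\ge1. \]
	For any functions $\alpha,\beta$ on $\Z^3$ bounded by one,
	\[ \sum_{\substack{\text{flags }(v,w)\\ \abs{v}\sim V,\ \abs{w}\sim W}} \alpha(v)\beta(w)\psi_h(v,w) \ll \abs{h}^3V^2W^2\,Y^{-\frac{1}{100}}. \]
\end{thm}
The sum has $O(V^2W^2)$ terms.
A typical $w$ occurs in about $V^2/W$ of them and a typical $v$ in about $W^2/V$, so one cannot expect cancellation for arbitrary weights unless $Y$ is large.
The theorem may be viewed as a relative, for $SL(3,\Z)$, of the bilinear forms in Kloosterman fractions of \cite{DFIBilinear}, although we use no amplifier.
For the count of flags without weights, see \cite{HK}.

The proof has three steps.
We first sort the vectors $v$ into thin cones and apply Cauchy's inequality to remove $\beta$, which leaves a sum over pairs $v,v'$ in one cone.
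We then slide $v$ and $v'$ independently along a common lattice direction $t$.
The determinant of $v,v',t$ does not change, and the phase becomes a Kloosterman fraction to a modulus dividing this determinant.
Both variables now have length about the square root of the modulus, where completion just fails, but together they cover a large part of the residue classes, and this is enough for a saving.

To pass from Theorem \ref{thm:Flags} to Theorem \ref{thm:Roots}, we parameterize pairs of roots by ternary quadratic forms.
This extends the correspondence of Gauss with binary forms that is used in \cite{DFI}, and the matrices that arise are those of \cite{Mao}.

\subsection{What is not proved}
We obtain nothing when one modulus is below the square root of the other.
This is also the range in which the last two terms of Theorem \ref{thm:But} matter.
We also do not prove the analog of Theorem \ref{thm:Bilinear} for $S_{w_l}$.
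By \eqref{eq:Salie}, the square-root cancellation in a Sali\'e sum is accounted for from the start, so any saving over the number of flags is a gain.
For $S_{w_l}$, an argument of the same kind would have to save $(C_1C_2)^{1/2}$ before it gained anything.

\section{Flags and their coordinates}
\label{sect:FlagBasics}
Since $w\times(v\times u)=v$ in \eqref{eq:xiDef}, we have the symmetry
\begin{align}
\label{eq:Symmetry}
	\xi_2(v,w)\equiv\xi_1(w,v)\pmod 1.
\end{align}

For primitive $\ell\in\Z^3$, the lattice $\ell^\perp\cap\Z^3$ has covolume $\abs{\ell}$.
By Pick's theorem, a set of $j$ non-collinear points in a translate of this lattice has convex hull of area at least $\frac12(j-2)\abs{\ell}$.
Hence, for $R\ge1$ and $b\in\Z$,
\begin{align}
\label{eq:Count1}
	\#\{y\in\Z^3\text{ primitive}:\ \abs{y}\le R,\ \ell\cdot y=0\} &\ll 1+R^2/\abs{\ell}, \\
\label{eq:Count2}
	\#\{y\in\Z^3:\ \abs{y}\le R,\ \ell\cdot y=b\} &\ll R+R^2/\abs{\ell}.
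\end{align}

The next proposition compares two flags with the same plane.
\begin{prop}
\label{prop:Pairs}
	Let $(v,w)$ and $(v',w)$ be flags with $v\times v'=kw$, $k\ne0$.
	Let $t,u\in\Z^3$ satisfy $q:=w\cdot t\ne0$ and $u\cdot w=1$, and put
	\[ \mu=u\cdot(t\times v), \qquad \mu'=u\cdot(t\times v'). \]
	\begin{enumerate}
	\item There are unique residues $j,j'$ modulo $k$ with $v'\equiv jv$ and $v\equiv j'v'\pmod k$, and
	\[ \xi_1(v,w)-\xi_1(v',w) \equiv -\frac{j+j'}{k}+\frac{v\cdot v'}{k}\paren{\frac{1}{\abs{v}^2}+\frac{1}{\abs{v'}^2}} \pmod 1. \]
	\item We have
	\[ \xi_2(v,w)-\xi_2(v',w) \equiv \frac{\mu-\mu'}{q}+\frac{w\cdot((v-v')\times t)}{q\abs{w}^2} \pmod 1. \]
	\item We have $t\times v\equiv\mu w$ and $t\times v'\equiv\mu'w\pmod q$.
	\item For $\sigma,\sigma'\in\Z$, define $w^*$ by $(v+k\sigma t)\times(v'+k\sigma't)=kw^*$, and put $z=1+\mu'\sigma-\mu\sigma'$.
	Then
	\[ w^*=w+\sigma\,t\times v'-\sigma'\,t\times v, \qquad w^*\cdot t=q, \]
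	and $w^*$ is primitive if and only if $(z,q)=1$.
	In that case, replacing $v,v',w$ by $v+k\sigma t,v'+k\sigma't,w^*$ multiplies $\mu$ and $\mu'$ by $\bar{z}$ modulo $q$.
	\end{enumerate}
\end{prop}
\begin{proof}
The vectors $v,\tilde{v}$ form a basis of $w^\perp\cap\Z^3$, so $v'=jv+k\tilde{v}$ for some $j\in\Z$, and therefore
\[ \xi_1(v,w)=-\frac{j}{k}+\frac{v\cdot v'}{k\abs{v}^2}. \]
The residue of $j$ is unique because $v$ is primitive.
Interchanging $v$ and $v'$ changes the sign of $k$, and part 1 follows.

For part 2, put $y=(v-v')\times u$.
The left side is $y\cdot w/\abs{w}^2$, while $y\cdot t=\mu-\mu'$ and $y\times w=v'-v$.
The claim is now the identity
\[ (y\cdot w)(w\cdot t)-(y\cdot t)\abs{w}^2=(y\times w)\cdot(w\times t). \]

For part 3, we have $(t\times v)\times w=qv$.
Taking the cross product with $u$ on the left gives $t\times v-\mu w=q\,u\times v$, and the same applies to $v'$.

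The two formulae in part 4 are immediate, and by part 3 they give $w^*\equiv zw\pmod q$.
A prime dividing $w^*$ must divide $q$, and a prime dividing $q$ divides $w^*$ exactly when it divides $z$.
Finally, if $u^*\cdot w^*=1$, then $u^*\cdot w\equiv\bar{z}\pmod q$.
As $t\times v$ and $t\times v'$ are unchanged by the shifts, the last assertion follows from part 3.
\end{proof}

\section{A bilinear form to a fixed modulus}
\label{sect:Sliding}
For a non-zero integer $q$, let $q^\sharp$ be its largest square-full divisor.
The proof of the next bound uses the principle that a large short sum forces many of its translates to be large; compare the sliding sums of Fouvry, Kowalski and Michel \cite{FKM}.
\begin{prop}
\label{prop:Sliding}
	Let $q,L\in\N$ and $\lambda,\mu,\mu'\in\Z$.
	Put $f(z)=\e{\lambda\bar{z}/q}$ if $(z,q)=1$, and $f(z)=0$ otherwise.
	Suppose that $\mu'\sigma-\mu\sigma'$ takes at least $q/E$ values modulo $q$ on $1\le\sigma,\sigma'\le L$.
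	Then for $\abs{a},\abs{a'}\le1$, the sum
	\[ \mathcal{B}=\sum_{\abs{\sigma},\abs{\sigma'}\le L} a(\sigma)a'(\sigma')f(1+\mu'\sigma-\mu\sigma') \]
	satisfies
	\[ \abs{\mathcal{B}}^4 \ll_\epsilon EL^8\paren{L^{-1}+q^{-\frac12+\epsilon}\,(q^\sharp)^{\frac12}\,(\lambda\mu\mu',q)^{\frac12}}. \]
\end{prop}
\begin{proof}
For $z$ modulo $q$, let
\[ B(z)=\sum_{\abs{i},\abs{i'}\le2L}\Bigl|\sum_{\abs{j}\le2L}f(z+\mu'i-\mu j)\wbar{f(z+\mu'i'-\mu j)}\Bigr|^2. \]
This is the sum of the fourth powers of the singular values of the matrix $(f(z+\mu'i-\mu j))_{\abs{i},\abs{j}\le2L}$.
If $z=1+\mu'\sigma_0-\mu\sigma_0'$ with $1\le\sigma_0,\sigma_0'\le L$, then the matrix of $\mathcal{B}$ is a submatrix of this one, so $\abs{\mathcal{B}}^4\ll L^4B(z)$.
There are at least $q/E$ such residues $z$, hence
\[ \abs{\mathcal{B}}^4 \ll \frac{EL^4}{q}\sum_{z\summod{q}}B(z) \ll \frac{EL^6}{q}\sum_{\abs{i},\abs{j}\le4L}\abs{\mathfrak{S}(\mu'i,\mu j)}, \]
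where
\[ \mathfrak{S}(b,b')=\sum_{z\summod{q}}f(z)\wbar{f(z+b)}\,\wbar{f(z+b')}f(z+b+b'). \]
This complete sum factors over the prime powers dividing $q$, and its phase is $\lambda$ times
\[ \frac1z-\frac{1}{z+b}-\frac{1}{z+b'}+\frac{1}{z+b+b'}=\frac{bb'(2z+b+b')}{z(z+b)(z+b')(z+b+b')}. \]
Modulo a prime $p\nmid2\lambda bb'$, the phase is a non-constant rational function with at most four poles, all simple.
If such a prime divides $q$ exactly once, its factor is $O(\sqrt{p})$ by Weil's bound \cite[Theorem 2]{MM}.
Estimating the other factors trivially gives
\[ \mathfrak{S}(b,b')\ll q^{\frac12+\epsilon}(q^\sharp)^{\frac12}(\lambda bb',q)^{\frac12}. \]
We use this when $ij\ne0$, together with $\sum_{0<\abs{i}\le4L}(i,q)^{1/2}\ll Lq^\epsilon$, and we use $\abs{\mathfrak{S}}\le q$ for the $O(L)$ remaining terms.
\end{proof}

\section{The proof of Theorem \ref{thm:Flags}}
\label{sect:FlagProof}
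By \eqref{eq:Symmetry} we may assume $h_2\ne0$.
We may also assume that $\alpha$ is supported on primitive vectors with $\abs{v}\sim V$.
By \eqref{eq:Count1}, each such $v$ belongs to $O(W^2/V)$ flags with $\abs{w}\le3W$.
Set
\[ K=Y^{\frac{1}{50}}, \qquad Z=Y^{\frac14}, \qquad \eta=\frac{KW}{V^2}\le1, \qquad N=\eta^2V^3=\frac{K^2W^2}{V}\ge Y. \]

\subsection{The cones}
Cut each face of the cube $[-1,1]^3$ into $\lceil1/\eta\rceil^2$ equal squares, assigning each boundary point to just one square.
The cones over the squares partition $\R^3\setminus\{0\}$.
There are $O(\eta^{-2})$ of them, a plane through the origin meets $O(\eta^{-1})$ of them, and none contains two opposite vectors.

Fix a cone $\mathcal{C}$, and call the line through the center of its square the axis.
Let $g$ be the symmetric matrix acting as $V^{-1}$ on the axis and as $(\eta V)^{-1}$ on its orthogonal complement.
Then $\det g=N^{-1}$, and $\abs{vg}\le\kappa$ for $v\in\mathcal{C}$ with $\abs{v}\sim V$, where $\kappa\ge1$ is an absolute constant.
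By reduction theory for the lattice $\Z^3g^{-1}$, there is a basis $\ell_1,\ell_2,\ell_3$ of $\Z^3$, of determinant one, for which the numbers $S_i=\kappa\abs{\ell_ig^{-1}}$ satisfy
\[ S_1\le S_2\le S_3, \qquad S_1S_2S_3\asymp N. \]
We use the coordinates $v_i=\ell_i\cdot v$.
The vectors of $\mathcal{C}$ in the support of $\alpha$ have $\abs{v_i}\le S_i$.

Let $t=\ell_1\times\ell_2$, the vector with coordinates $(0,0,1)$.
For every vector $v$,
\begin{align}
\label{eq:tCross}
	t\times v=v_1\ell_2-v_2\ell_1.
\end{align}
Since $(\ell_1g^{-1})\times(\ell_2g^{-1})=N\,tg$, we have $\abs{tg}\ll S_3^{-1}$.
Similarly $y\times y'=N\,(yg\times y'g)g$ for any $y,y'\in\R^3$, and this has length at most $KW\abs{yg}\abs{y'g}$.
So for $v,v'\in\mathcal{C}$ in the support of $\alpha$,
\begin{align}
\label{eq:CrossBds}
	\abs{v\times v'}\ll KW, \qquad \abs{v\times t}\ll KW/S_3.
\end{align}

Call $\mathcal{C}$ \emph{good} if $S_1\ge Z$.
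A vector $v$ with $\abs{v}\sim V$ in any other cone satisfies $\abs{\ell\cdot v}<Z$ for some primitive $\ell$ with $\abs{\ell}\le Z/(\eta V)$.
This last quantity is at most $V$, because $Z\le W$.
By \eqref{eq:Count2}, the number of such $v$ is
\[ \ll\sum_{0<\abs{\ell}\le Z/(\eta V)}\frac{ZV^2}{\abs{\ell}}\ll\frac{Z^3}{\eta^2}=\frac{Z^3V^3}{N}\le V^3Y^{-\frac14}. \]
They contribute $O(V^2W^2Y^{-1/4})$ to the sum in the theorem, which is acceptable.

\subsection{Cauchy's inequality}
Let $\mathcal{S}$ be the contribution of the good cones.
Fix a smooth function $F\ge0$ on $\R^3$, equal to one on $1\le\abs{y}\le2$ and supported on $\frac12\le\abs{y}\le3$.
There are $O(W^3/\eta)=O(V^2W^2/K)$ pairs $(\mathcal{C},w)$ with $\abs{w}\sim W$ for which $w^\perp$ meets $\mathcal{C}$.
Therefore
\[ \abs{\mathcal{S}}^2\ll\frac{V^2W^2}{K}\sum_{\mathcal{C}\text{ good}}\ \sum_{w\text{ primitive}}F(w/W)\Bigl|\sum_{v\in\mathcal{C}\cap w^\perp}\alpha(v)\psi_h(v,w)\Bigr|^2. \]
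On opening the square, the diagonal terms contribute $O(V^2W^2)$ to the multiple sum.
Distinct primitive vectors in one cone are linearly independent, so the other terms belonging to $\mathcal{C}$ are
\[ \mathcal{D}(\mathcal{C})=\sum_{k\ne0}\ \sum_{\substack{v,v'\in\mathcal{C},\ w\text{ primitive}\\ v\times v'=kw}}\alpha(v)\wbar{\alpha(v')}F(w/W)\psi_h(v,w)\wbar{\psi_h(v',w)}. \]
Here $\abs{k}\ll K$ by \eqref{eq:CrossBds}.
We will show that every good cone satisfies
\begin{align}
\label{eq:DBd}
	\mathcal{D}(\mathcal{C})\ll\abs{h}^5N^2K^{\frac12}Z^{-\frac14+\epsilon}.
\end{align}
As $\eta^{-2}N^2=K^2V^2W^2$ and $K^{5/2}Z^{-1/4}=Y^{-1/80}$, the sum of \eqref{eq:DBd} over the cones is $O(\abs{h}^5V^2W^2)$.
Then $\abs{\mathcal{S}}^2\ll\abs{h}^5V^4W^4/K$, which proves the theorem.

\subsection{The reduction to a fixed modulus}
Put
\[ A=S_1S_2\ge Z^2, \qquad M=\begin{pmatrix}v_1&v_2\\v_1'&v_2'\end{pmatrix}, \qquad \Delta=\det M. \]
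Then $\abs{\Delta}\le2A$, and $\Delta=(v\times v')\cdot t=kq$ with $q=w\cdot t$.

Each pair $v,v'$ determines $(k,w)$ up to sign, so $\mathcal{D}(\mathcal{C})$ has $O(N^2)$ terms.
Of these, $O(N^2/Z)$ have $v_1v_1'(v_1-v_1')\Delta=0$, and we discard them.
In the remaining terms we apply parts 1 and 2 of Proposition \ref{prop:Pairs}.
By \eqref{eq:CrossBds}, the last term of part 2 is $O(K/S_3)$, so dropping it costs $O(\abs{h}N^2K/Z)$ in total.
Both errors are within \eqref{eq:DBd}.

Now fix $M$, a divisor $k$ of $\Delta$, and the residues of $v_3$ and $v_3'$ modulo $k$.
If there are terms with these data, choose one of them, $(v,v',w)$.
The others then arise from it as in part 4 of Proposition \ref{prop:Pairs}, with
\[ \abs{\sigma},\abs{\sigma'}\le L:=\lceil2S_3/\abs{k}\rceil\asymp S_3/\abs{k}. \]
(The last relation holds since $\abs{k}\ll K\le S_3$.)
The residues $j,j'$ of part 1 are the same for all of these terms.
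The phase coming from part 2, combined with the condition that $w^*$ be primitive, is $f(1+\mu'\sigma-\mu\sigma')$, where $f$ is the function of Proposition \ref{prop:Sliding} with modulus $\abs{q}$ and $\lambda=\sgn(q)h_2(\mu-\mu')$.

Two smooth factors remain.
The first is $F(w^*/W)$.
Since $w^*$ is an affine function of $(\sigma,\sigma')$, Fourier inversion separates the variables in this factor at a cost of $O(1)$.
The second is the value at $y=(v+k\sigma t)/V$, $y'=(v'+k\sigma't)/V$ of
\[ F(y)F(y')\,\e{\frac{h_1\,y\cdot y'}{k}\paren{\frac{1}{\abs{y}^2}+\frac{1}{\abs{y'}^2}}}. \]
The derivatives of this function on $\R^6$ up to order four are $O(\abs{h}^4)$, so its Fourier transform has $L^1$-norm $O(\abs{h}^4)$.
The terms with our fixed data thus contribute $O(\abs{h}^4\sup\abs{\mathcal{B}})$, the supremum being over $a,a'$ in Proposition \ref{prop:Sliding}.

We next find a value of $E$.
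Suppose $\abs{\sigma},\abs{\sigma'}\le L$ and $\mu'\sigma\equiv\mu\sigma'\pmod q$.
By \eqref{eq:tCross} and part 3 of Proposition \ref{prop:Pairs}, the integers $\sigma v_i'-\sigma'v_i$, $i=1,2$, are multiples of $q$.
They are at most $2LS_i$ in absolute value, and they determine $(\sigma,\sigma')$ because $\Delta\ne0$.
Since $\abs{q}\le2A/\abs{k}\le LS_1$, there are $O(L^2A/q^2)$ such pairs $(\sigma,\sigma')$.
It follows that $\mu'\sigma-\mu\sigma'$ takes $\gg q^2/A$ values on $1\le\sigma,\sigma'\le L$, so we may take $E\ll A/\abs{q}$.

The same two facts show that $(\mu,q)$, $(\mu',q)$ and $(\mu-\mu',q)$ divide, respectively, the three factors of
\[ G=\gcd(v_1,v_2)\,\gcd(v_1',v_2')\,\gcd(v_1-v_1',v_2-v_2'). \]
We also have $q^\sharp\le\Delta^\sharp$ and $L^{-1}\ll\abs{k}A^{-1/2}\ll\abs{k/q}^{1/2}$.
Proposition \ref{prop:Sliding} now gives
\begin{align*}
	\mathcal{B} &\ll L^2A^{\frac14+\epsilon}\abs{q}^{-\frac38}\paren{\abs{h}\abs{k}\Delta^\sharp G}^{\frac18} \\
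	&\ll \abs{h}L^2A^{\frac14+\epsilon}K^{\frac12}\abs{\Delta}^{-\frac38}(\Delta^\sharp G)^{\frac18}.
\end{align*}
Summing over the $k^2$ pairs of residues and the $O(A^\epsilon)$ divisors $k$, we find that what is left of $\mathcal{D}(\mathcal{C})$ is
\begin{align}
\label{eq:SumOverM}
	\ll\abs{h}^5S_3^2A^{\frac14+\epsilon}K^{\frac12}\sum_M\abs{\Delta}^{-\frac38}(\Delta^\sharp G)^{\frac18}.
\end{align}

\subsection{The sum over $M$}
There are $O(A^{1+\epsilon})$ matrices $M$ with a given determinant $\Delta\ne0$.
Indeed, at least one of the products $v_1v_2'$ and $v_2v_1'$ is non-zero; we choose the factors of the other in $O(A)$ ways and apply the divisor bound.
Therefore
\[ \sum_M\abs{\Delta}^{-\frac34}(\Delta^\sharp)^{\frac14}\ll A^{1+\epsilon}\sum_{s\text{ square-full}}s^{-\frac12}\sum_{b\le2A/s}b^{-\frac34}\ll A^{\frac54+\epsilon}. \]
Next, since $S_1\le S_2$,
\[ \sum_{\substack{0<\abs{y_1}\le2S_1\\ \abs{y_2}\le2S_2}}\gcd(y_1,y_2)^{\frac34}\ll\sum_{b\le2S_1}b^{\frac34}\frac{S_1S_2}{b^2}\ll A. \]
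As $G^{1/4}$ is at most the sum of the $\frac34$-th powers of its three factors, and $v_1v_1'(v_1-v_1')\ne0$, this gives $\sum_MG^{1/4}\ll A^2$.

By Cauchy's inequality the sum over $M$ in \eqref{eq:SumOverM} is $O(A^{13/8+\epsilon})$.
So \eqref{eq:SumOverM} is $O(\abs{h}^5N^2K^{1/2}A^{-1/8+\epsilon})$, and \eqref{eq:DBd} follows from $A\ge Z^2$.

\section{The proof of Theorem \ref{thm:Roots}}
\label{sect:RootsProof}
In this section implied constants may depend on $D_1,D_2$ and $\epsilon$, but exponents written $O(1)$ are absolute.
An admissible $c$ has $O((c_1c_2)^\epsilon)$ pairs of roots, so we may assume that $X_0$ is large.
Note that $X_0\le\min(C_1,C_2)$, since $X_1^2X_2=C_1^3$ and $X_1X_2^2=C_2^3$.

We absorb the conditions $c_i\sim C_i$ and $(c_i,2D_1D_2)=1$ into $\alpha$ and $\beta$.
If $D_1=b^2D$, then $\rho_{h_1}(D_1c_2;c_1)=\rho_{bh_1}(Dc_2;c_1)$, so we may also assume that $D_1$ is square-free.

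\subsection{Ternary forms}
For a symmetric matrix $Q$, write $Q(y,y')=yQy'^T$ and $Q[y]=Q(y,y)$, and let $Q^*$ be the adjugate.
Then
\begin{align}
\label{eq:Adjugate}
	Q^*(y\times y',y\times y'')=Q[y]\,Q(y',y'')-Q(y,y')\,Q(y,y'').
\end{align}
Let $\mathcal{Q}$ be the set of integral symmetric $3\times3$ matrices of determinant $d=-D_1^2D_2$, on which $\Gamma$ acts by $Q\mapsto\gamma Q\gamma^T$.
Call $Q\in\mathcal{Q}$ admissible if $Q_{11}=c_1$ and $Q^*_{33}=-D_1c_2$ for an admissible $c$.
Such a matrix has a unique decomposition $Q=x\Lambda x^T$ with
\begin{align}
\label{eq:LDU}
	x=\begin{pmatrix}1&&\\ \nu_1/c_1&1&\\ \nu_3/c_1&\nu_2/c_2&1\end{pmatrix}, \qquad \Lambda=\diag\paren{c_1,-\frac{D_1c_2}{c_1},\frac{D_1D_2}{c_2}}.
\end{align}
The group $U$ acts by left multiplication on $x$, hence freely, and each orbit has one representative with $0\le\nu_1,\nu_3<c_1$ and $0\le\nu_2<c_2$.
\begin{prop}
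\label{prop:Gauss}
	The map $Q\mapsto(c,\nu_1,\nu_2)$ is a bijection from the $U$-orbits of admissible matrices to the triples consisting of an admissible $c$ and roots of
	\[ \nu_1^2\equiv D_1c_2\pmod{c_1}, \qquad \nu_2^2\equiv D_2c_1\pmod{c_2}. \]
\end{prop}
\begin{proof}
Multiplying out \eqref{eq:LDU}, we find $Q_{12}=\nu_1$, $Q_{13}=\nu_3$, $Q^*_{23}=D_1\nu_2$ and
\begin{gather*}
	Q_{22}=\frac{\nu_1^2-D_1c_2}{c_1}, \qquad Q_{23}=\frac{\nu_1\nu_3-D_1\nu_2}{c_1}, \\
	Q_{33}=\frac{c_2\nu_3^2-D_1(\nu_2^2-D_2c_1)}{c_1c_2}.
\end{gather*}
Suppose $Q$ is integral.
Then $\nu_1,\nu_3\in\Z$, and the formula for $Q_{33}$ shows $D_1\nu_2^2\in\Z$, so $\nu_2\in\Z$ because $D_1$ is square-free.
The entries $Q_{22}$ and $Q_{33}$ give the two congruences, and $Q_{23}$ forces $\nu_3\equiv D_1\nu_2\wbar{\nu_1}\pmod{c_1}$.
Conversely, given the two roots, this choice of $\nu_3$ has $c_2\nu_3^2\equiv D_1\nu_2^2\pmod{c_1}$, and it makes all of the entries integral.
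\end{proof}

For admissible $Q$, put
\[ \mathcal{F}(Q)=\alpha(c_1)\beta(c_2)\,\e{\frac{h_1\nu_1}{c_1}+\frac{h_2\nu_2}{c_2}}, \qquad Q^+=x\abs{\Lambda}x^T, \]
where $\abs{\Lambda}$ is taken entrywise.
The matrix $Q^+$ is positive definite of determinant $\abs{d}$, and $\abs{Q[y]}\le Q^+[y]$.
Set $\mathcal{F}(Q)=0$ for all other $Q$.
The sum in Theorem \ref{thm:Roots} is then
\[ \mathcal{W}=\sum_{Q\in U\backslash\mathcal{Q}}\mathcal{F}(Q). \]

\subsection{A partition of unity}
When the forms are indefinite, their automorphism groups are infinite, and we need a smooth substitute for a fundamental domain.
Let $R\le X_0$ be a large parameter.
Fix a smooth function $0\le\omega\le1$ on $\R$, equal to one on $[-1,1]$ and supported on $[-2,2]$.
For a real symmetric matrix $P$, put
\[ \phi(P)=\omega(\Tr P/R)\,\omega(4\det P-4\abs{d}) \]
if $P$ is positive definite, and $\phi(P)=0$ otherwise.
This is a smooth function, and on its support the eigenvalues of $P$ lie between $R^{-2}$ and $R$, up to constant factors.
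With $\omega_1(s)=(1-\omega(2s))/s$, define
\[ \Phi(P)=\phi(P)\,\omega_1\Bigl(\sum_{\gamma\in\Gamma}\phi(\gamma P\gamma^T)\Bigr), \qquad \Psi(P)=\sum_{\gamma\in\Gamma}\Phi(\gamma P\gamma^T). \]
Only matrices $\gamma$ with entries $O(R^{3/2})$ affect $\Phi$, so its derivatives up to order four are $\ll R^{O(1)}$.
Hence the Fourier transform of $\Phi$, as a function on $\R^6$, has $L^1$-norm $\ll R^{O(1)}$.
Also $0\le\Psi\le1$, and $\Psi(Q^+)=1$ as soon as some $\gamma Q^+\gamma^T$ has trace at most $R$.

\begin{prop}
\label{prop:Cusp}
	The number of $U$-orbits of admissible $Q$ with $c_i\sim C_i$ and $\Psi(Q^+)\ne1$ is $O((C_1C_2)^{1+\epsilon}R^{-1/4})$.
	If $D_1,D_2<0$, there are none.
\end{prop}
\begin{proof}
The diagonal entries of a reduced form equivalent to $Q^+$ have product $O(1)$.
If $\Psi(Q^+)\ne1$, their sum exceeds $R$, so the least of them is $O(R^{-1/2})$.
Thus some non-zero $s\in\Z^3$ has $Q^+[s]\ll R^{-1/2}$, and since $R$ is large, the integer $Q[s]$ vanishes.
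This is impossible when $D_1,D_2<0$, for then $Q=Q^+$.

In general, write $sx=(y_1/c_1,y_2/c_2,y_3)$ with $0\ne y\in\Z^3$.
Then
\begin{gather*}
	c_2y_1^2+D_1D_2c_1y_3^2=D_1y_2^2, \\
	y_1^2\ll R^{-\frac12}C_1, \qquad y_2^2\ll R^{-\frac12}C_1C_2, \qquad y_3^2\ll R^{-\frac12}C_2,
\end{gather*}
and we may assume that $y$ is primitive.
If $y_1y_3=0$, then $D_2c_1$ or $D_1c_2$ is a square, which happens for $O(C_1C_2X_0^{-1/2})$ pairs $c$.

Otherwise $(y_1,y_3)=1$, because $(y_1,y_3)^2$ divides $D_1$.
For fixed $y$, each of $c_1,c_2$ determines the other, $c_1$ lies in $O(1)$ classes modulo $y_1^2$, and $c_2$ lies in one class modulo $y_3^2$.
The number of $c$ is therefore
\[ \ll\min\paren{\frac{C_1}{y_1^2},\frac{C_2}{y_3^2}}\le\frac{(C_1C_2)^{1/2}}{\abs{y_1y_3}}. \]
Summing over $y$ gives $O((C_1C_2)^{1+\epsilon}R^{-1/4})$ pairs $c$.
By Proposition \ref{prop:Gauss}, each belongs to $O((C_1C_2)^\epsilon)$ orbits.
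\end{proof}

\subsection{Unfolding}
We insert the factor $\Psi(Q^+)$ into $\mathcal{W}$, with the error given by Proposition \ref{prop:Cusp}.
Since $U$ acts freely on admissible matrices, the resulting sum unfolds to
\begin{align}
\label{eq:Unfolded}
	\sum_{Q\in\mathcal{Q}}\ \sum_{\gamma\in U\backslash\Gamma}\mathcal{F}(\gamma Q\gamma^T)\,\Phi(P), \qquad P=\gamma^{-1}(\gamma Q\gamma^T)^+(\gamma^{-1})^T.
\end{align}
Let $\gamma$ have rows $v,\tilde{v},u$, and put $w=v\times\tilde{v}$.
By \eqref{eq:Adjugate}, the data of $\gamma Q\gamma^T$ are
\[ c_1=Q[v], \quad c_2=-\frac{Q^*[w]}{D_1}, \quad \frac{\nu_1}{c_1}=\frac{Q(v,\tilde{v})}{Q[v]}, \quad \frac{\nu_2}{c_2}=\frac{Q^*(w,v\times u)}{Q^*[w]}. \]
The decomposition \eqref{eq:LDU} of $\gamma Q\gamma^T$ writes $Q[y]$ as a sum of three terms.
The first is $Q(y,v)^2/Q[v]$ and the third is $d\,(y\cdot w)^2/Q^*[w]$.
So with $\varepsilon=-\sgn D_1$ and $\varepsilon'=\sgn(D_1D_2)$,
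\begin{align}
\label{eq:Majorant}
	P[y]=\varepsilon Q[y]+(1-\varepsilon)\frac{Q(y,v)^2}{Q[v]}+(\varepsilon'-\varepsilon)\frac{d\,(y\cdot w)^2}{Q^*[w]}.
\end{align}

Consider a non-zero term of \eqref{eq:Unfolded}.
From $\abs{Q[y]}\le P[y]$, the entries of $Q$ are $O(R)$, so only $O(R^6)$ matrices $Q$ occur.
From $P[v]=c_1$ and $P^*[w]=\abs{D_1}c_2$, we get
\begin{align}
\label{eq:Sizes}
	R^{-1}\ll\frac{\abs{v}}{\sqrt{C_1}},\ \frac{\abs{w}}{\sqrt{C_2}}\ll R.
\end{align}
With $\xi_1,\xi_2$ as in \eqref{eq:xiDef}, the vectors $\tilde{v}-\xi_1v$ and $v\times u-\xi_2w$ have lengths $\abs{w}/\abs{v}$ and $\abs{v}/\abs{w}$.
Hence
\[ \frac{\nu_1}{c_1}-\xi_1\ll\frac{R\abs{w}}{C_1}\ll R^2X_1^{-\frac12}, \qquad \frac{\nu_2}{c_2}-\xi_2\ll\frac{R^2\abs{v}}{C_2}\ll R^3X_2^{-\frac12}. \]
The absolute values of the terms of \eqref{eq:Unfolded} sum to $O((C_1C_2)^{1+\epsilon})$, because $\Psi\le1$.
So we may replace the exponential in $\mathcal{F}$ by $\psi_h(v,w)$, with error $O(\abs{h}R^3X_0^{-1/2}(C_1C_2)^{1+\epsilon})$.

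We now fix $Q$ and divide the range \eqref{eq:Sizes} into $O(\log^2R)$ pieces $\abs{v}\sim V$, $\abs{w}\sim W$.
On each piece,
\[ V^2W^2\ll R^4C_1C_2, \qquad Y\gg R^{-3}X_0^{\frac12}. \]
The weight $\alpha(c_1)$ depends only on $v$, and $\beta(c_2)$, extended by zero off $\N$, depends only on $w$.
By \eqref{eq:Majorant}, $P$ is the sum of a function of $v$ and a function of $w$, so Fourier inversion separates the variables in $\Phi(P)$ at a cost of $R^{O(1)}$.
The condition $(c_1,c_2)=1$ is detected by
\[ \int_0^1\Bigl(\sum_{b\mid c_1}\mu_{\text{M\"ob}}(b)\e{b\theta}\Bigr)\Bigl(\sum_{b\mid c_2}\e{-b\theta}\Bigr)d\theta, \]
where $\mu_{\text{M\"ob}}$ is the M\"obius function, at a cost of $(C_1C_2)^\epsilon$.

Theorem \ref{thm:Flags} now applies, provided $R\le X_0^{1/7}$, and we conclude
\[ \mathcal{W}\ll(C_1C_2)^{1+\epsilon}\paren{R^{-\frac14}+\abs{h}^3R^{O(1)}X_0^{-\frac{1}{200}}}. \]
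Choosing $R$ to be a sufficiently small absolute power of $X_0$ proves the theorem.
If $D_1,D_2<0$, the term $R^{-1/4}$ is absent, and we take $R$ to be a large constant.

\section{The proofs of Theorems \ref{thm:Primes} and \ref{thm:AllRanks}}
\label{sect:Primes}
If $X^{3/4}\le C_1,C_2\le X$, then $X_0\ge X^{1/2}$.
Applying Theorem \ref{thm:Roots} in these ranges and the trivial bound elsewhere, we find an absolute $\delta_0>0$ such that
\begin{align}
\label{eq:PrimeWeyl}
	\sum_{p_1,p_2\le X}\alpha(p_1)\beta(p_2)\,\rho_{h_1}(D_1p_2;p_1)\,\rho_{h_2}(D_2p_1;p_2)\ll\abs{h}^3X^{2-\delta_0}
\end{align}
for $h\ne0$ and $\abs{\alpha},\abs{\beta}\le1$.
Here and below, tuples with a repeated prime, or with a prime dividing $2D_1D_2$, contribute a negligible amount and may be included or omitted freely.
We will also use Heath-Brown's bound \cite[Corollary 4]{HB} in the form
\begin{align}
\label{eq:HB}
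	\sum_{2<p_1,p_2\le X}\alpha(p_1)\beta(p_2)\leg{p_1}{p_2}\ll X^{\frac32+\epsilon}.
\end{align}

\subsection{Two primes}
The upper bound for $\abs{\mathcal{P}(X)}$ is trivial.
If $p_1\ne p_2$ are both $1$ modulo $8D_1D_2$, they have $2+2\leg{p_1}{p_2}$ pairs of roots, so the lower bound follows from \eqref{eq:HB} and the prime number theorem in progressions.

By \eqref{eq:PrimeWeyl} and the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}, the error term in Theorem \ref{thm:Primes} is $O(X^2/H+H^5X^{2-\delta_0})$ for any $H\ge1$.
We take $H=X^{\delta_0/6}$.

\subsection{Higher rank}
The case $r=2$ of Theorem \ref{thm:AllRanks} is contained in Theorem \ref{thm:Primes}, so suppose $r\ge3$.
The upper bound for $\abs{\mathcal{P}_r(X)}$ is again trivial.
For the lower bound, it is enough to count tuples of primes $p_i\equiv1\pmod4$ with $\leg{p_i}{p_{i+1}}=1$ for all $i<r$.
We expand $\prod_{i<r}\frac12\paren{1+\leg{p_i}{p_{i+1}}}$.
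Every non-constant term contains one of the symbols, and \eqref{eq:HB} applied to its two variables bounds the sum of that term by $O(X^{r-1/2+\epsilon})$.

For the equidistribution, it suffices as before to show that
\begin{align}
\label{eq:ChainWeyl}
	\sum_{p_1,\ldots,p_r\le X}\ \prod_{i=1}^r\rho_{h_i}(p_{i-1}p_{i+1};p_i)\ll_r\abs{h}^3X^{r-\min(\delta_0,\frac12)}
\end{align}
for $0\ne h\in\Z^r$.

Suppose first that $h_i\ne0$ for some $1<i<r$, and fix all of the primes except $p_{i-1}$ and $p_{i+1}$.
Only the $i$-th factor involves both of these.
Write $p=p_i$.
For $p\nmid y$,
\[ \rho_{h_i}(y;p)=\frac{1}{p-1}\sum_{\chi\summod{p}}\chi(y)\sum_{\nu\summod{p}}\wbar{\chi}(\nu)^2\,\e{\frac{h_i\nu}{p}}, \]
and the inner sum is at most $\sqrt{p}$ in absolute value when $p\nmid h_i$.
A bounded sequence $a$ on $[1,X]$ satisfies $\sum_\chi\abs{\sum_ya(y)\chi(y)}^2\ll X^2$, since $p\le X$.
By Cauchy's inequality, the sum over $p_{i-1}$ and $p_{i+1}$ is $O_r(X^2p^{-1/2})$, and summing over the other primes gives $O_r(X^{r-1/2})$.
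The terms with $p\mid h_i$ contribute $O_r(\abs{h}X^{r-1})$.

In the remaining case we may assume, by symmetry, that $h_1\ne0$ and $h_2=0$.
Fix $p_3,\ldots,p_r$ and the residues of $p_1$ and $p_2$ modulo $4$.
Put $D=-1$ if both residues are $3$, and $D=1$ otherwise.
The first factor in \eqref{eq:ChainWeyl} vanishes unless $\leg{p_2}{p_1}=1$, and in that case quadratic reciprocity gives $\leg{p_1}{p_2}=D$ and $\rho_0(Dp_1;p_2)=2$.
The product of the first two factors is therefore
\[ \frac12\paren{1+D\leg{p_3}{p_2}}\rho_{h_1}(p_2;p_1)\,\rho_0(Dp_1;p_2). \]
No other factor involves $p_1$, so \eqref{eq:PrimeWeyl} applies with $(D_1,D_2)=(1,D)$.
This proves \eqref{eq:ChainWeyl}, and with it Theorem \ref{thm:AllRanks}.

\begin{thebibliography}{99}

\bibitem{BFG} D. Bump, S. Friedberg and D. Goldfeld, \emph{Poincar\'e series and Kloosterman sums for $SL(3,\Z)$}, Acta Arith. \textbf{50} (1988), 31--89.

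\bibitem{But0} J. Buttcane, \emph{On sums of $SL(3,\Z)$ Kloosterman sums}, Ramanujan J. \textbf{32} (2013), 371--419.

\bibitem{But1} J. Buttcane, \emph{The arithmetic Kuznetsov formula on $GL(3)$, I: The Whittaker case}, arXiv:1708.09685.

\bibitem{But2} J. Buttcane, \emph{The arithmetic Kuznetsov formula on $GL(3)$, II: The general case}, arXiv:1909.09232.

\bibitem{DT} M. Drmota and R. F. Tichy, \emph{Sequences, discrepancies and applications}, Lecture Notes in Math. 1651, Springer, 1997.

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.

\bibitem{DFIBilinear} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. \textbf{128} (1997), 23--43.

\bibitem{DFIWeyl} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Weyl sums for quadratic roots}, Int. Math. Res. Not. (2012), 2493--2549.

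\bibitem{DKSZ} A. Dunn, B. Kerr, I. E. Shparlinski and A. Zaharescu, \emph{Bilinear forms in Weyl sums for modular square roots and applications}, Adv. Math. \textbf{375} (2020), 107369.

\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{The sliding-sum method for short exponential sums}, arXiv:1307.0135.

\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.

\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{HK} T. Horesh and Y. Karasik, \emph{Counting flags of primitive lattices}, arXiv:2202.12724.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Katz} N. M. Katz, \emph{Sommes exponentielles}, Ast\'erisque \textbf{79} (1980).

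\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Equidistribution from the Chinese Remainder Theorem}, arXiv:2003.12965.

\bibitem{Kuz} N. V. Kuznetsov, \emph{The Petersson conjecture for cusp forms of weight zero and the Linnik conjecture. Sums of Kloosterman sums}, Mat. Sb. \textbf{111(153)} (1980), 334--383.

\bibitem{Linnik} Yu. V. Linnik, \emph{Additive problems and eigenvalues of the modular operators}, Proc. Internat. Congr. Math. (Stockholm, 1962), 270--284.

\bibitem{Mao} Z. Mao, \emph{A fundamental lemma for metaplectic correspondence}, J. Reine Angew. Math. \textbf{496} (1998), 107--129.

\bibitem{MM} C. J. Moreno and O. Moreno, \emph{Exponential sums and Goppa codes. I}, Proc. Amer. Math. Soc. \textbf{111} (1991), 523--531.

\bibitem{SSZ} I. D. Shkredov, I. E. Shparlinski and A. Zaharescu, \emph{On the distribution of modular square roots of primes}, arXiv:2009.03460.

\bibitem{Toth} \'A. T\'oth, \emph{Roots of quadratic congruences}, Internat. Math. Res. Notices (2000), 719--739.

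\bibitem{Zehavi} S. Zehavi, \emph{On the joint distribution of the roots of pairs of polynomial congruences}, arXiv:2003.13100.

\end{thebibliography}

\end{document}
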